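\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\epsilon}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Twisted K\"ahler-Einstein metrics and equivariant K-stability]{Twisted
K\"ahler-Einstein metrics and K-stability under arbitrary groups of symmetries}
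\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Fano variety admits a K\"ahler-Einstein metric if it is
K-stable with respect to special degenerations equivariant under some
group of automorphisms. The group need not be compact or reductive. We
prove the same for twisted, weighted and coupled K\"ahler-Einstein
equations on klt pairs, in arbitrary K\"ahler classes and for an
arbitrary klt twisting current, with no uniformity in the stability
condition. In this generality one has to allow degenerations with
irrational weights, as we show by an example on $\PP^2$. They are not
needed when the current has algebraic singularities.
\end{abstract}

\maketitle

\section{Introduction}

By the work of Chen-Donaldson-Sun~\cite{CDS} and Tian~\cite{Tian15}, the
existence of a K\"ahler-Einstein metric on a Fano manifold is decided by
the Futaki invariants of its special degenerations.
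Datar-Sz\'ekelyhidi~\cite{DS} showed that in the presence of a compact
group of automorphisms only equivariant degenerations need to be tested.
For singular Fano varieties and reductive groups this follows from
Zhuang~\cite{Zh} and Liu-Xu-Zhuang~\cite{LXZ}. Our first result removes
the assumption on the group. As in \cite{DS}, we write K-stable for what
is often called K-polystable.

\begin{thm}\label{thm:fano}
Let $M$ be a Fano manifold, or a $\Q$-Fano variety, and let $G$ be any
subgroup of $\mathrm{Aut}(M)$. If $M$ is K-stable with respect to
$G$-equivariant special degenerations, then it admits a
K\"ahler-Einstein metric.
\end{thm}

Equivariance has the same meaning as in \cite{DS, Zh}: the action of $G$
extends to the total space, preserving the fibers and commuting with
$\C^*$. The action on the central fiber need not be faithful. This
matters, because in \cite[Example 4.12]{Zh} a threefold with an action
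of the additive group is put forward to show that reductivity cannot be
dropped, which is in conflict with Theorem~\ref{thm:fano}. In
Section~\ref{sec:examples} we exhibit an equivariant destabilizing
degeneration of that threefold. The additive group acts trivially on its
central fiber.

Theorem~\ref{thm:fano} is a special case of a result for the system
\begin{equation}\label{eq:intro}
\Ric(\eta_i) - dd^c\log g_i(m_{\eta_i}) = \eta_1+\dots+\eta_k+[\Delta]+\theta,
\qquad \eta_i\in c_1(L_i),\quad 1\le i\le k.
\end{equation}
Here $(X,\Delta)$ is a projective klt pair, the $L_i$ are ample
$\R$-line bundles, $\theta$ is a closed positive klt current, and the
$g_i$ are positive functions of the moment maps $m_{\eta_i}$ of a compact
torus $T$. For $k=1$ this includes twisted K\"ahler-Einstein metrics and
twisted K\"ahler-Ricci solitons. For $\theta=0$ and $g_i=1$ we get the
coupled K\"ahler-Einstein metrics of Hultgren-Witt Nystr\"om~\cite{HW}.

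We describe degenerations by valuations. Divisorial special valuations
give ordinary special degenerations, and the remaining special
valuations give degenerations with irrational weights. The twisted
Futaki invariant is denoted by $\beta(v)$. See
Definition~\ref{defn:stable} for the details.

\begin{thm}\label{thm:main}
Let $G$ be any group of automorphisms of $X$ which contains and
centralizes $T$, and preserves $\Delta$, $\theta$ and the $L_i$. Then
\eqref{eq:intro} has a solution with bounded $T$-invariant potentials if
and only if $\beta(v)\ge0$ for all $G$-invariant special valuations $v$,
with equality only for products. If $\theta$ has algebraic singularities,
for instance if it has bounded potentials, then it is enough to test
divisorial $v$.
\end{thm}

One would like to use only ordinary degenerations for every $\theta$, but
that statement is false.

\begin{thm}\label{thm:example}
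There is a klt current $\theta\in c_1(\cO(2))$ on $\PP^2$, smooth away
from one point, such that $\beta(v)>0$ for every nontrivial divisorial
valuation, while $\Ric(\eta)=\eta+\theta$ has no solution in $c_1(\cO(1))$.
\end{thm}

Earlier results for general currents assume uniform stability. These are
due to Berman-Boucksom-Jonsson~\cite{BBJ}, to Han-Li~\cite{HL}, who allow
singularities, weights and automorphisms, and to Darvas-Zhang~\cite{DZ},
who allow big classes. Semipositive twisting forms were studied by
Ross-Sz\'ekelyhidi~\cite{RS}. For coupled metrics on Fano manifolds,
Fujita-Hashimoto~\cite{FH} proved that existence is equivalent to reduced
uniform Ding stability for a maximal torus. For log Fano pairs,
uniformity was removed in \cite{LXZ}, and for their solitons by
Blum-Liu-Xu-Zhuang~\cite{BLXZ}. Theorem~\ref{thm:main} removes it for the
whole system \eqref{eq:intro}. In particular it proves the statement on
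twisted solitons left as an expectation in \cite[Section 2]{DS}, and
shows that coupled Ding polystability implies the existence of coupled
K\"ahler-Einstein metrics. We do not treat big classes. For constant
scalar curvature metrics, a counterexample to the Yau-Tian-Donaldson
conjecture in its non-uniform form has been announced by Liu~\cite{Liu}.

Our proof is variational. When there is no solution we construct a
destabilizing ray as in \cite{BBJ, DZ}, and then a valuation, using
Xu's theorem~\cite{Xu20} as in Blum-Liu-Xu~\cite{BLX}. The main new point
is the choice of the ray. We build it from the nearest points of the
sublevel sets of the Ding functional, in the $L^2$ Mabuchi metric. This
forces the valuation to be invariant under all symmetries, and prevents
it from being a product. Nearest points are used in a similar way in the
study of Hadamard spaces by Adams-Ballmann~\cite{AB}, and the conclusion
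is analogous to Kempf's theorem~\cite{Kempf} in invariant theory. We then
reduce the finite generation of the valuation to the theorem of
\cite{LXZ}.

Section~\ref{sec:prelim} contains the definitions and the basic
properties of $\beta$. Theorems~\ref{thm:fano} and \ref{thm:main} are
proved in Section~\ref{sec:proof}, and Section~\ref{sec:examples} contains
applications and the proof of Theorem~\ref{thm:example}. Two ingredients
are postponed: finite generation to Section~\ref{sec:fg}, and the
necessity of stability to Section~\ref{sec:necessity}.

\section{Twisted coupled solitons}\label{sec:prelim}

Let $X$ be a normal projective variety of dimension $n$, and $\Delta$ an
effective $\Q$-divisor with $(X,\Delta)$ klt. Let $L_1,\dots,L_k$ be ample
$\R$-line bundles, and let $\theta$ be the curvature of a
plurisubharmonic (psh) metric $e^{-\psi}$ on $-(K_X+\Delta)-\sum L_i$.
Smooth metrics $e^{-\phi_i}$ on the $L_i$ define a measure
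$\mu=e^{-\psi-\sum\phi_i}$ on $X$. We always assume that $\theta$ is
\emph{klt}, meaning that $\mu$ is finite. We will see after
Lemma~\ref{lem:approx} that $X$ is then of Fano type, so
$H^1(X,\cO_X)=0$. On a compact K\"ahler manifold with K\"ahler classes
in place of the $L_i$, Nadel vanishing gives $H^2(X,\cO_X)=0$, so that
case is included in our setting.

We are also given a compact torus $T$ acting on $X$ and preserving $\Delta$
and $\theta$, and positive continuous functions $g_i$ on $\mathfrak t^*$.
Let $\cG$ be the group of all automorphisms of $X$ which commute with $T$
and preserve $\Delta$, $\theta$ and each $L_i$. It is a closed subgroup of
a projective linear group. The $\cG$-fixed subspace of
$\mathrm{Pic}(X)_\R$ is rational, so we can fix very ample line bundles
$N_1,\dots,N_l$, preserved by $\cG$, such that each $L_i$ is a
nonnegative combination of them. Fix a maximal compact torus
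$\widetilde T\supset T$ of $\cG$, lifts of its action to the $N_j$, and
invariant Fubini-Study metrics on the $N_j$. Each nonzero
$L=\sum p_jN_j$ with $p_j\ge0$ then has a metric with curvature
$\omega_L$, and a moment map for $T$. We take the $\phi_i$ to be these
metrics and write $\omega_i=\omega_{L_i}$. Inequalities $L\le L'$ refer to
the coefficients $p_j$. Pluripotential theory is done on a fixed
$T$-equivariant log resolution $\pi:Y\to X$, and
$dd^c=\frac{\sqrt{-1}}{2\pi}\partial\dbar$. We write $\Psi(\eps)$ for a
quantity tending to zero with $\eps$.

Let $\cE^p(L)$ be the space of $T$-invariant $\omega_L$-psh functions of
finite $p$-energy. A \emph{psh path} is a family $u_t$ such that
$u_{\mathrm{Re}\,\zeta}(x)$ is $\omega_L$-psh in $(x,\zeta)$. A
\emph{geodesic} is the largest psh path with given endpoints. By
convexity in $t$, a sequence of psh paths which is locally uniformly
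bounded in $L^1$ has a subsequence converging in $L^1$ for each $t$.

Berman-Witt Nystr\"om~\cite[Section 2]{BW} extended the probability
measure $\MA_{L,g}(u)=c\,g(m_u)(\omega_L+dd^cu)^n$ from smooth $u$ to
$\cE^1(L)$, together with its primitive $E_{L,g}$, normalized by
$E_{L,g}(0)=0$. We omit $g$ when $g=1$. We need the following properties.
\begin{itemize}
\item[(E1)] $\MA_{L,g}$ is bounded above and below by positive multiples of
$\MA_L$. For $u\le u'$ the same holds for $E_{L,g}(u')-E_{L,g}(u)$ and
$E_L(u')-E_L(u)$. The energy $E_{L,g}$ is upper semicontinuous in $L^1$,
and $E_{L,g}(u')-E_{L,g}(u)\le\int(u'-u)\MA_{L,g}(u)$. It is affine along
geodesics, and hence convex along psh paths. If $P$ denotes the psh
envelope and $f$ is continuous and $T$-invariant, then
$E_{L,g}(P(u+\eps f))$ has derivative $\int f\,\MA_{L,g}(u)$ at $\eps=0$.
\end{itemize}
In \cite{BW} the class $L$ is rational. If $L\le L'\le(1+\eps)L$ and $u$ is
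smooth and $\omega_L$-psh, then
$(\omega_{L'}+dd^cu)^n\ge(\omega_L+dd^cu)^n$, and both the total masses
and the moment maps differ by $O(\eps)$. So, in total variation and
uniformly in $u$,
\begin{equation}\label{eq:TV}
\|\MA_{L',g}(u)-\MA_{L,g}(u)\|\le\Psi(\eps),\qquad
|E_{L',g}(u)-E_{L,g}(u)|\le\Psi(\eps)\sup|u|.
\end{equation}
For rational classes this passes to bounded $u$ by regularization, and
it then defines $\MA_{L,g}$ and $E_{L,g}$ for real $L$ as uniform limits.
Geodesics for $L$ and $L'$ with the same bounded endpoints differ by
$O(\eps)$. Thus (E1) holds for real $L$ on bounded potentials, and on
$\cE^1(L)$ by the usual truncation.

Write $\MA_i, E_i$ for $\MA_{L_i,g_i}, E_{L_i,g_i}$. For a tuple
$u=(u_1,\dots,u_k)$ and $s\in(0,1]$, put $U=\sum u_i$ and
\[
\cL_s(u)=-\frac1s\log\int_Xe^{-sU}d\mu,\qquad D_s=\cL_s-\sum E_i,\qquad
J(u)=\sum\big(\sup u_i-E_i(u_i)\big).
\]
We omit $s$ when $s=1$. A \emph{solution} of \eqref{eq:intro} is a tuple of
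bounded $T$-invariant potentials with
$\MA_i(u_i)=e^{-U}\mu/\int e^{-U}d\mu$ for all $i$.
\begin{itemize}
\item[(E2)] $\cL_s$ is convex along psh paths \cite{BP, Ber}; see also
\cite{DZ}. The sets $\{\sup u_i=0,\ J\le C\}$ are compact in $L^1$,
and $\cL_s(u)$ is continuous in $(s,u)$ on them. Moreover
$e^{-U}\in L^p(\mu)$ for all $p$, and $\mu$ has an $L^q$ density on $Y$ for
some $q>1$ \cite{BBEGZ, GZ}.
\item[(E3)] With the metric $d_2$ of Di Nezza-Lu~\cite{DL}, $\cE^2(L)$ is a
complete CAT(0) space whose geodesics are the ones above
\cite[Theorems 1.1, 1.2]{Gup}. Decreasing sequences with limit in
$\cE^2(L)$ converge, and
$E_L(u)+E_L(u')-2E_L(P(u,u'))\le d_2(u,u')\le\sup|u-u'|$. If $u_t$,
$t\in[0,1]$, is the geodesic from $0$ to a bounded $u$, then
$d_2(0,u)^2=\int\dot u_0^2\,\MA_L(0)$.
\end{itemize}
The last formula is proved in \cite{DL} when $u$ is the envelope of a
smooth function, and it passes to decreasing limits because
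$\dot u_0=\inf_tu_t/t$. We write $d$ for the product metric on
$\prod\cE^2(L_i)$. The functionals $D_s$ and $J$ are continuous for it.

As usual, (E1) and (E2) imply that a solution minimizes $D$, and that a
minimizer of $D$ on $\prod\cE^1(L_i)$ satisfies the equations. Such a
minimizer is bounded by \cite{EGZ}. We also have
\begin{equation}\label{eq:lower}
D_s\ge-C(1+J).
\end{equation}
Indeed, normalize $\sup u_i=0$. Then $J$ is linear along the geodesic from
$0$ to $u$, while $D_s$ is convex along it and is bounded on $\{J\le1\}$.

An element $h\in\cG$ acts by $h\cdot u_i=u_i\circ h+h\cdot0$, where
$h^*\omega_i=\omega_i+dd^c(h\cdot0)$ and $E_{L_i}(h\cdot0)=0$. This is an
isometry which preserves psh paths and changes $E_i$ by a constant. Since
$h$ preserves $\Delta$ and $\theta$, there are constants $\chi(h)$ and $C_h$
with
\begin{equation}\label{eq:action}
D(h\cdot u)=D(u)+\chi(h),\qquad |D_s(h\cdot u)-D_s(u)|\le C_h.
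\end{equation}

\subsection*{Valuations}
Unless stated otherwise, valuations are quasi-monomial. We write $A(v)$
for the log discrepancy with respect to $(X,\Delta)$. On some log
resolution, $v$ is monomial with weights $a_1,\dots,a_r>0$ in local
coordinates $z_1,\dots,z_n$, centered at a general point of its center.
We can assume that the exceptional divisor and the preimage of $\Delta$
lie in $z_1\cdots z_r=0$. Let
\[
\Pi_t=\{|z_j|^2<e^{-ta_j}\text{ for }j\le r,\ \ |z_j|<1\text{ for }j>r\},\qquad
v(\varphi)=-\lim_{t\to\infty}t^{-1}\sup_{\Pi_t}\varphi.
\]
This is the Kiselman number of a quasi-psh function $\varphi$. It is
additive and independent of the chart, and $v(\log|f|^2)=v(f)$. Since
the supremum over $\Pi_t$ of a psh function is convex in $t$, we have
\begin{equation}\label{eq:schwarz}
\sup_{\Pi_t}\varphi\le C-tv(\varphi)\qquad
\text{for all $\omega_L$-psh }\varphi\le0.
\end{equation}
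Put $v(\theta)=v(\psi)$ and $A_\theta(v)=A(v)-v(\theta)$. We say that
$\theta$ has \emph{algebraic singularities} if
$v(\theta)=\sum c_jv(\mathfrak a_j)$ for finitely many ideals
$\mathfrak a_j$ and real numbers $c_j$ independent of $v$.

We use two results from \cite{BFJ} and \cite[Appendix B]{BBJ}. First, the
multiplier ideals on $Y$ satisfy
\begin{equation}\label{eq:mult}
v(\cJ(m\varphi))\le mv(\varphi)\le v(\cJ(m\varphi))+CA(v).
\end{equation}
Second,
\begin{equation}\label{eq:crit}
\int_Xe^{-\varphi}d\mu<\infty\quad\Longleftrightarrow\quad
\lambda(\varphi):=\sup_{v\text{ nontrivial}}\frac{v(\theta)+v(\varphi)}{A(v)}<1.
\end{equation}
In particular $A_\theta\ge cA$ for some $c>0$, and $v(\varphi)=0$ when
$\varphi$ has finite energy. By Skoda's theorem, $v(\varphi)\le CA(v)$ for
all $\omega_L$-psh $\varphi$.

\begin{lem}\label{lem:approx}
Let $e^{-\varphi}$ be a $T$-invariant psh metric on an $\R$-line bundle $Q$.
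There are line bundles $Q_m$ with $Q_m-mQ$ bounded, and $T$-invariant
linear systems $\Lambda_m\subset|Q_m|$, whose base ideals $\fb_m$ satisfy
$|v(\fb_m)-mv(\varphi)|\le CA(v)$ for all $m$ and $v$.
\end{lem}
\begin{proof}
Write $Q$ as a real combination of line bundles and obtain $Q'_m$ by rounding
down the coefficients of $mQ$. Choose a line bundle $N$ on $X$ and an
effective $T$-invariant divisor $F$ on $Y$ with $\pi^*N-F$ sufficiently
ample, and let $Q_m=Q'_m+N$. By Nadel vanishing and Castelnuovo-Mumford
regularity, $\cO(\pi^*Q_m-F)\otimes\cJ(m\varphi)$ is globally generated for
all $m$. Its sections define $\Lambda_m$, and the estimate follows from
\eqref{eq:mult} and $v(F)\le CA(v)$.
\end{proof}

Applying this to $\psi$, with $m$ large and $M\in\Lambda_m$ general, we find
that $(X,\Delta+\frac1mM)$ is log Fano. So $X$ is of Fano type.

\begin{lem}\label{lem:attained}
If $\varphi$ is $T$-invariant and $\omega_L$-psh, and $\lambda(\varphi)>0$, then
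the supremum in \eqref{eq:crit} is attained by a $T$-invariant
quasi-monomial valuation.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:approx} to the metric given by $\psi$ and $\varphi$. The
set of all real valuations with $A\le1$ is compact for pointwise
convergence, since $A$ is lower semicontinuous \cite{JM} and
$|v(f)|\le C_fA(v)$. Retracting onto a log resolution of two ideals
preserves their values and does not increase $A$. So the continuous
functions $v(\fb_m)/m$ converge uniformly on this set, and their limit
attains a maximum, at least $\lambda(\varphi)$, at some $v_0$.

By \cite[Theorem 1.1]{Xu20}, a finite log canonical threshold of a graded
sequence of ideals on a klt pair is computed by a quasi-monomial
valuation. For the valuation ideals of $v_0$ this gives, after scaling, a
quasi-monomial $w$ with $A(w)\le A(v_0)$ and $w(\fb)\ge v_0(\fb)$ for all
ideals $\fb$. Extend $w$ to $T_\C\times X$, trivially on the first factor,
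and push it forward by the action map. The result is $T$-invariant. It is
Abhyankar, being the restriction of an Abhyankar valuation, and hence
quasi-monomial. Since the action map is isomorphic to a projection, its
log discrepancy is at most $A(w)$. It agrees with $w$ on the invariant
ideals $\fb_m$, so it attains the supremum.
\end{proof}

\subsection*{Twisted stability}
A \emph{ray} is a psh path $(u_t)_{t>0}$ in $\cE^1(L)$ with $u_t\le C(1+t)$.
It is \emph{normalized} if $0\le u_t\le Ct$, and \emph{$v$-admissible} if
$\sup_{\Pi_t}u_t$ is bounded above. When $u_t\le Ct$, the Legendre transform
$\hat u_\tau=\inf_t(u_t-t\tau)\le0$ is $\omega_L$-psh or identically $-\infty$,
and $u_t=\sup_\tau(\hat u_\tau+t\tau)$. By \eqref{eq:schwarz},
\begin{equation}\label{eq:adm}
u\text{ is $v$-admissible}\quad\Longleftrightarrow\quad
v(\hat u_\tau)\ge\tau\ \text{ for all }\tau.
\end{equation}
So admissibility does not depend on the chart. It also follows that
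normalized admissible rays satisfy $u_t\le CA(v)t$, and that the bound for
$\sup_{\Pi_t}u_t$ is the same for all of them. From \eqref{eq:schwarz} for
$\psi$ we get $\mu(\Pi_t)\ge ce^{-tA_\theta(v)}$. Therefore a tuple of
$v$-admissible rays satisfies
\begin{equation}\label{eq:Lbound}
\cL_s(u_t)\le tA_\theta(v)/s+C.
\end{equation}

For a set $\cV$ of one or two $T$-invariant valuations, define
\[
S_{L,g}(\cV)=\sup\Big\{\limsup_{t\to\infty}E_{L,g}(u_t)/t\ :\
u\text{ is $v$-admissible for all }v\in\cV\Big\}.
\]
Replacing $u_t$ by $\max(u_t-C,0)$, we see that normalized rays suffice. For
these the limit exists, by convexity.

This is the usual weighted expected vanishing order. For rational $L$ and
divisible $m$, filter $R_m=H^0(X,mL)$ by the function
$\nu(s)=\min_{v\in\cV}v(s)$. Choose a basis of $T$-eigenvectors $s_j$, of
weights $\alpha_j$, compatible with this filtration $\cF$, and put
\[
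S^m_{L,g}(\cV)=\frac{\sum_jg(\alpha_j/m)\,\nu(s_j)}{m\sum_jg(\alpha_j/m)}.
\]

\begin{prop}\label{prop:S}
Let $v\in\cV$.
\begin{itemize}
\item[(a)] If $L\le L'\le(1+\eps)L$, then
$|S_{L',g}(\cV)-S_{L,g}(\cV)|\le\Psi(\eps)A(v)$.
\item[(b)] If $L$ is rational, then $S^m_{L,g}(\cV)\to S_{L,g}(\cV)$, and
$S^m_{L,g}(v)\le S_{L,g}(v)+\Psi(1/m)A(v)$ uniformly in $v$.
\item[(c)] If $S_{L,g}(\{v,v'\})=S_{L,g}(v)=S_{L,g}(v')$, then $v=v'$.
\end{itemize}
\end{prop}
\begin{proof}
(a) An admissible ray for $L$ is one for $L'$, and dividing an admissible
ray for $L'$ by $1+\eps$ gives one for $L$. Now use \eqref{eq:TV} and
$0\le u_t\le CA(v)t$.

(b) We first adapt Blum-Jonsson~\cite{BJ}. Form the Okounkov body of $L$
using eigen-coordinates at a $T$-fixed point of $Y$. The weight of an
eigensection, divided by $m$, is then an affine function of its point $x$
in the body, so we can view $g$ as a function of $x$. The sum defining
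$S^m_{L,g}$ is the $g$-weighted average of numbers $H_m(x)$, over all but
$o(m^n)$ of the points of $\frac1m\mathbf Z^n$ in the body. Here
$0\le H_m\le H\le CA(v)$, where $H$ is the concave transform of $\cF$, and
the average of $H-H_m$ tends to zero by Boucksom-Chen~\cite{BC}. Riemann
sums of $gH$ converge uniformly over concave functions $0\le H\le1$. So
$S^m_{L,g}$ converges to $\sigma_g(\cF)=\int gH/\int g$, with the stated
uniform upper bound. Comparing one weight space at a time, we also see
that for $\cF'\subset\cF$ the differences $\sigma_g(\cF)-\sigma_g(\cF')$ and
$\sigma_1(\cF)-\sigma_1(\cF')$ are comparable.

It remains to prove $S_{L,g}(\cV)=\sigma_g(\cF)$. The rays
$b^m_t=\frac1m\log\sum_je^{t\lfloor\nu(s_j)\rfloor}|s_j|^2$ are admissible.
Let $\cF_m\subset\cF$ be the filtration generated by giving $s_j$ the weight
$\lfloor\nu(s_j)\rfloor$. The slope of $E_{L,g}(b^m_t)$ at infinity is
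$\sigma_g(\cF_m)$: the derivative is the weighted integral of a Hamiltonian
over a translate of $X$ in projective space, the translates converge as
cycles to the central fiber, and the Duistermaat-Heckman formula applies
there (see also \cite{HL}). We have $\sigma_1(\cF_m)\to\sigma_1(\cF)$ by
\cite[Theorems 3.58, 3.60]{Xubook}, and so $\sigma_g(\cF_m)\to\sigma_g(\cF)$.
This gives $S_{L,g}(\cV)\ge\sigma_g(\cF)$.

Conversely let $u$ be a normalized admissible ray, and let
$w=\max(u,b^m-C)$ with $C$ so large that $w$ is normalized. By the
Ross-Witt Nystr\"om correspondence \cite{RW}, \cite[Section 3]{DZ}, the
slope of $E_L(w_t)$ is at most
\[
\frac1{L^n}\int_0^\infty\int_Y(\omega_L+dd^c\hat w_\tau)^n\,d\tau.
\]
By Darvas-Xia~\cite{DX} and the monotonicity of non-pluripolar masses
\cite{WN}, the inner integral is at most
$\lim_pn!\,p^{-n}h^0(Y,pL\otimes\cJ(p\hat w_\tau))$. By \eqref{eq:mult} and
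\eqref{eq:adm} these sections have $\nu\ge p\tau-C$. So the slope of
$E_L(w_t)$ is at most $\sigma_1(\cF)$. By (E1), the slope of
$E_{L,g}(u_t)\le E_{L,g}(w_t)$ is then at most
$\sigma_g(\cF_m)+C(\sigma_1(\cF)-\sigma_1(\cF_m))$. Let $m\to\infty$.

(c) Suppose $v\ne v'$, and choose $j$ with $p_j>0$. After possibly
exchanging $v$ and $v'$, there is $s\in H^0(qN_j)$ with $v'(s)<v(s)$. Fix
rational $a,\eps>0$ with $aq+\eps<p_j$. For rational $L'\ge L$ and divisible
$m$, choose a section $s'$ of $m(L'-(aq+\eps)N_j)$ with $v(s')=v'(s')=0$.
The nonzero elements of $s^{am}s'H^0(\eps mN_j)\subset H^0(mL')$ have
$v\ge amv(s)$ and $v'\le amv'(s)+C\eps m$. Take $\eps$ small. Then for all
$\tau$ in a fixed interval, the subspace $\{\min(v,v')\ge m\tau\}$ has
codimension at least $cm^n$ in $\{v\ge m\tau\}$. By (b),
$S_{L',g}(v)-S_{L',g}(\{v,v'\})$ has a positive lower bound as $L'\to L$,
and (a) gives a contradiction.
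\end{proof}

We write $S_i=S_{L_i,g_i}$ and $S=\sum S_i$. For $T$-invariant $v$ define
\[
\beta(v)=A_\theta(v)-S(v),\qquad
\delta=\inf_{v\text{ nontrivial}}\frac{A_\theta(v)}{S(v)}.
\]
Since $S\le CA\le C'A_\theta$, we have $\delta>0$.

Next we discuss products. Call a holomorphic vector field $\xi$ tangent to
$\Delta$ \emph{split} if its imaginary flow $\exp(\sqrt{-1}t\xi)$ is
relatively compact. It then lies in the Lie algebra of an algebraic
torus. On an equivariant log resolution, take eigen-coordinates at a
general point of the fixed component which attracts almost all orbits of
$\rho_t=\exp(-t\xi/2)$. There $\xi=\sum_{j\le r}a_jz_j\partial_{z_j}$ with
$a_j>0$, and we let $\wt_\xi$ be the monomial valuation with weights $a_j$.
Lift $\xi$ to each $N_j$ with weight zero over this component. Then
$\wt_\xi(s)$ is the least eigenvalue of $\xi$ occurring in a section $s$. It
follows that a vector field $\xi$ tangent to $\Delta$ is split, with
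$\wt_\xi=v$, if and only if some lift to $N_1$ satisfies
\begin{equation}\label{eq:product}
v(\xi s-v(s)s)>v(s)\qquad\text{for all nonzero }s\in H^0(mN_1),\ m\ge1.
\end{equation}
Indeed, \eqref{eq:product} makes $\xi$ diagonalizable, with eigenspaces
that split the filtration of $v$. Note that \eqref{eq:product} is an
affine condition on $\xi$.

For a potential $u$, let $\rho_t^\#u$ be the potential of the metric pulled
back by the lifted flow.

\begin{lem}\label{lem:flow}
Let $\xi$ be split and commute with $T$, and let $v=\wt_\xi$. A ray $u$ is
$v$-admissible if and only if $\sup_X\rho_t^\#u_t$ is bounded above. If
$u$ is a bounded potential, invariant under $T$ and the imaginary flow, then
$b_t=\rho_{-t}^\#u$ is a $v$-admissible ray which is bounded below, and
$E_{L,g}(b_t)=E_{L,g}(u)+tS_{L,g}(v)$.
\end{lem}
\begin{proof}
The map $\rho_t$ takes $\Pi_0$ onto $\Pi_t$ and preserves suitable local
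trivializations of the $N_j$. An upper bound for an $\omega_L$-psh function
on $\Pi_0$ gives one on $X$, so the first claim follows. Up to a bounded
error, $b_t$ is a positive combination of functions
$\log\sum e^{tv(s_j)}|s_j|^2$ with the $s_j$ eigenbases, so it is bounded
below. The equivariance of $\MA_{L,g}$ gives
$E_{L,g}(\rho_t^\#u')=E_{L,g}(u')-et$ for all $u'$, with a constant $e$. By
the first claim all admissible rays have slope at most $e$, and $b$ is
admissible with slope $e$. So $e=S_{L,g}(v)$.
\end{proof}

\begin{defn}\label{defn:stable}
Let $R=\bigoplus_{m_1,\dots,m_l\ge0}H^0(X,\sum m_jN_j)$, and let $R(N_j)$ be
the section ring of $N_j$. A valuation $v$ is \emph{special} if $\gr_vR$ is
finitely generated, and for each $j$ there is a log Fano pair
$(X,\Delta+B_j)$, with $B_j\ge0$ and $-(K_X+\Delta+B_j)$ proportional to
$N_j$, whose degeneration to $\mathrm{Proj}\,\gr_vR(N_j)$ is klt. It is a
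\emph{product} if $v=\wt_\xi$ for a split $\xi$ whose complex flow preserves
$\theta$. For $T\subset G\subset\cG$, our data are
\emph{$G$-equivariantly K-stable} if $\beta(v)\ge0$ for all $G$-invariant
special $v$, with equality only for products.
\end{defn}

If $v=\mathrm{ord}_E$ is special and $G$-invariant, its Rees algebras define
$G$-equivariant test configurations of the $(X,N_j)$, with normal
central fibers of Fano type. If $N_j$ is a multiple of $-(K_X+\Delta)$,
then the degeneration of $B_j$ is $\Q$-Cartier and can be dropped, so we
have a special degeneration in the usual sense. In the K\"ahler-Einstein
case $\beta(v)$ is its Futaki invariant, up to a positive factor
\cite{Fuj, Li}.

The following two results are proved in Sections~\ref{sec:necessity} and
\ref{sec:fg} respectively. Recall that a quasi-monomial valuation can be
written as $v_a$, on a suitable resolution, with weights $a\in\R^r_{>0}$
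linearly independent over $\Q$. Then for each rational function $f$ the
map $b\mapsto v_b(f)$ is linear near $a$.

\begin{prop}\label{prop:necessary}
If \eqref{eq:intro} has a solution, then $\beta(v)\ge0$ for every
$T$-invariant valuation $v$, with equality only for products.
\end{prop}

\begin{prop}\label{prop:special}
Suppose that $\delta\le1$, and that $v=v_a$ is nontrivial and $T$-invariant
with $A_\theta(v)=\delta S(v)$. Then for all $b$ in a neighborhood of $a$, the
valuation $v_b$ is special and is fixed by the stabilizer of $v$ in $\cG$,
and $S(v_b)$ is linear in $b$. If $v_b$ is a product for all rational $b$
near $a$, then $v$ is a product.
\end{prop}

The main step is the following.

\begin{prop}\label{prop:main}
If \eqref{eq:intro} has no solution, then $\delta\le1$, and there is a
nontrivial $\cG$-invariant valuation $v$ with $A_\theta(v)=\delta S(v)$. If
$\delta=1$, we can choose $v$ not to be a product.
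\end{prop}

\section{Proof of the main result}\label{sec:proof}

We first explain how a divergent sequence of potentials produces a
valuation.

\begin{lem}\label{lem:ray}
Let $s_j\to s$ in $(0,1]$ and $\kappa\ge0$. Let $u^j$ be tuples of bounded
potentials with $\sup u^j_i=0$, $\ell_j=J(u^j)\to\infty$ and
$D_{s_j}(u^j)\le C-\kappa\ell_j$. Let $u^j_t$, $t\in[0,\ell_j]$, be the
geodesics from $0$ to $u^j$. A subsequence converges to a tuple of rays
$u_{i,t}\le0$ with $\sum E_i(u_{i,t})\ge-t$. There are a nontrivial
$T$-invariant valuation $v$ and constants $c_i$ such that the rays
$u_{i,t}-c_it$ are $v$-admissible and
\begin{equation}\label{eq:ci}
\sum c_i+A_\theta(v)/s\le-1-\kappa.
\end{equation}
In particular $A_\theta(v)/s+\kappa\le S(v)$.
\end{lem}
\begin{proof}
We have $u^j_i\le u^j_{i,t}\le0$, so $\sup u^j_{i,t}=0$. Also
$\sum E_i(u^j_{i,t})=-t$. Put $\tau_0=-1-\kappa$. By the convexity of
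$D_{s_j}$ we have $\cL_{s_j}(u^j_t)\le C+\tau_0t$. By (E1) and (E2), a
subsequential limit satisfies
\[
\sup u_{i,t}=0,\qquad \sum E_i(u_{i,t})\ge-t,\qquad \cL_s(u_t)\le C+\tau_0t.
\]
Being convex and bounded above, $u_{i,t}$ decreases in $t$, and its limit
has supremum $0$. So $\hat u_{i,\tau}\not\equiv-\infty$ exactly when
$\tau\le0$, and the same holds for $U_t=\sum u_{i,t}$.

For $\tau\in(\tau_0,0]$ and every $t$,
\[
\int e^{-s\hat U_\tau}d\mu\ge e^{st\tau}\int e^{-sU_t}d\mu\ge e^{st(\tau-\tau_0)-sC}.
\]
So the integral is infinite, and $\lambda(s\hat U_\tau)\ge1$ by
\eqref{eq:crit}. Since $\hat U_\tau$ is concave in $\tau$, the function
$\lambda(s\hat U_\tau)$ is convex, and it is also at least $1$ at $\tau_0$.
Lemma~\ref{lem:attained} gives a $T$-invariant $v$ with
$v(\hat U_{\tau_0})\ge A_\theta(v)/s>0$.

The function $f(\tau)=v(\hat U_\tau)$ is convex and nondecreasing. If $0$
were a subgradient at $\tau_0$, then $f\ge f(\tau_0)$ everywhere. By
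\eqref{eq:schwarz} we would get $v(U_1)>0$, which is impossible for
finite energy. So after rescaling $v$ we can assume that $1$ is a
subgradient, and then
\[
v(\hat U_\tau)\ge A_\theta(v)/s+\tau-\tau_0\qquad\text{for all }\tau\le0.
\]
Let $c_i=\sup_{\tau\le0}(\tau-v(\hat u_{i,\tau}))$. By \eqref{eq:adm} the ray
$u_{i,t}-c_it$ is admissible. For $\tau=\sum\tau_i$ we have
$\hat U_\tau\ge\sum\hat u_{i,\tau_i}$, so
\[
\sum\big(\tau_i-v(\hat u_{i,\tau_i})\big)\le\tau-v(\hat U_\tau)\le\tau_0-A_\theta(v)/s.
\]
This proves \eqref{eq:ci}. Finally $-1\le\sum(c_i+S_i(v))$ by the definition
of $S_i$.
\end{proof}

\begin{lem}\label{lem:inv}
Suppose in Lemma~\ref{lem:ray} that $s\le\delta$. Then $s=\delta$ and
$A_\theta(v)=\delta S(v)$. If $h\in\cG$ satisfies
$d(h\cdot u^j,u^j)=o(\ell_j)$, then $h$ fixes $v$.
\end{lem}
\begin{proof}
The first claim follows from $A_\theta(v)\le sS(v)\le\delta S(v)\le A_\theta(v)$.
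Let $w^j_{i,t}$, $t\in[0,\ell_j]$, be the geodesic from $P(0,h\cdot0)$ to
$P(u^j_i,h\cdot u^j_i)$. It lies below both $u^j_{i,t}$ and
$h\cdot u^j_{i,t}$. By (E1) and (E3) the total energy at its far end is at
least $-\ell_j-o(\ell_j)$. A subsequential limit is therefore a tuple of
rays with
\[
w_{i,t}\le\min(u_{i,t},h\cdot u_{i,t}),\qquad\sum E_i(w_{i,t})\ge-t-C.
\]
Let $v'$ be the translate of $v$ with polydiscs $h^{-1}(\Pi_t)$. The rays
$w_{i,t}-c_it$ are admissible for both $v$ and $v'$, so by \eqref{eq:ci}
\[
\sum S_i(\{v,v'\})\ge-1-\sum c_i\ge A_\theta(v)/s=S(v).
\]
Since $S_i(\{v,v'\})\le S_i(v)=S_i(v')$, equality holds for each $i$.
Proposition~\ref{prop:S}(c) gives $v=v'$.
\end{proof}

We now prove Proposition~\ref{prop:main}. For $c>\inf D_s$, the set
$\{D_s\le c\}$ is closed and convex in the complete CAT(0) space
$\prod\cE^2(L_i)$. Let $p_c$ be its nearest point to $0$, and let
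$r(c)=d(0,p_c)$. By uniqueness $p_c$ is $\widetilde T$-invariant. It is the
limit of its truncations, which are bounded and $\widetilde T$-invariant.
Note that adding constants to a tuple $u$ does not change $D_s(u)$, $J(u)$
or $d(h\cdot u,u)$.

\subsection{The case $\delta<1$}
Fix $s\in(\delta,1)$, and a valuation $w$ with $A_\theta(w)<sS(w)$. By
\eqref{eq:Lbound} there is a tuple of normalized $w$-admissible rays with
$D_s(u_t)\le C-\eps t$ for some $\eps>0$. Since $d(0,u_t)\le Ct$, we get
$r(c)\le C(1+|c|)$ for all $c\in\R$. The function $r$ is convex and
nonincreasing, so it is Lipschitz.

Let $h\in\cG$ and $c'=c+C_h$. By \eqref{eq:action}, both $p_c$ and
$h\cdot p_c$ lie in $\{D_s\le c'\}$. Their distances from $0$ are at most
$r(c)+d(0,h\cdot0)\le r(c')+C'$, with $C'$ independent of $c$. Their
midpoint has distance at least $r(c')$ from $0$, so the CAT(0) inequality
gives
\[
d(h\cdot p_c,p_c)^2\le4(r(c')+C')^2-4r(c')^2=O(|c|)\qquad\text{as }c\to-\infty.
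\]
On the other hand $J(p_c)\ge|c|/C-1$ by \eqref{eq:lower}. Thus
$J(p_c)\to\infty$ and $d(h\cdot p_c,p_c)=o(J(p_c))$.

Choose $s_j\searrow\delta$, and increasing finite sets $F_j\subset\cG$ with
dense union. Truncating a suitable $p_c$ for $s=s_j$ and subtracting
constants, we obtain bounded $u^j$ with $\sup u^j_i=0$,
$D_{s_j}(u^j)\le0$, $J(u^j)\ge j$, and $d(h\cdot u^j,u^j)\le J(u^j)/j$ for
$h\in F_j$. Lemmas~\ref{lem:ray} and \ref{lem:inv} give a valuation $v$ with
$A_\theta(v)=\delta S(v)$, fixed by all the $F_j$. The stabilizer of $v$ is
closed, being the stabilizer of a collection of flags, so $v$ is
$\cG$-invariant.

\subsection{The case $\delta\ge1$}
Now take $s=1$. We claim that $\chi=0$. Otherwise $\chi(h)<0$ for some $h$,
and $D(h^j\cdot0)=D(0)+j\chi(h)$. We have $J(h^j\cdot0)\le Cj$, and
$J(h^j\cdot0)\to\infty$ by \eqref{eq:lower}. Lemma~\ref{lem:ray} then applies
with some $\kappa>0$, and gives $A_\theta(v)<S(v)$. This contradicts
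$\delta\ge1$.

So the sublevel sets of $D$ are $\cG$-invariant, and $h\cdot p_c$ is the
nearest point of $\{D\le c\}$ to $h\cdot0$. The nearest point projection
in a CAT(0) space does not increase distances. Hence for all $h\in\cG$,
\[
d(h\cdot p_c,p_c)\le d(h\cdot0,0),\qquad d(0,h\cdot p_c)\ge d(0,p_c).
\]
Let $c$ decrease to $\inf D$ along a sequence. Then $J(p_c)\to\infty$, since
otherwise (E1) and (E2) would give a minimizer of $D$, and so a solution.
Truncating, we obtain bounded $\widetilde T$-invariant tuples $q^j$ with
$D(q^j)\le C$ and $\ell_j=J(q^j)\to\infty$, such that for all $h\in\cG$
\begin{equation}\label{eq:q}
d(h\cdot q^j,q^j)\le d(h\cdot0,0)+1,\qquad d(0,h\cdot q^j)^2\ge d(0,q^j)^2-1.
\end{equation}
Apply Lemmas~\ref{lem:ray} and \ref{lem:inv} to $u^j_i=q^j_i-\sup q^j_i$. We
find that $\delta=1$, and that $v$ is $\cG$-invariant with $\beta(v)=0$.

Suppose that $v=\wt_\xi$ is a product. The vector fields whose complex
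flows preserve $\Delta$ and $\theta$ form a vector space, and
\eqref{eq:product} is affine in $\xi$. So after averaging we can assume
that $\xi$ commutes with $\widetilde T$. Its flow then lies in $\cG$, and its
imaginary flow lies in $\widetilde T$ by maximality. Let
$b_{i,t}=\rho_{-t}^\#0$ for the class $L_i$. The derivative $\dot b_i$ at
$t=0$ is a smooth Hamiltonian, which is nonconstant since $\xi\ne0$. By
Lemma~\ref{lem:flow}, $\int\dot b_i\,\MA_i(0)=S_i(v)$.

The $u_{i,t}$ are $\widetilde T$-invariant, so $\rho_t^\#u_{i,t}-c_it$ is a
psh path. It is bounded above by Lemma~\ref{lem:flow}, so it decreases in
$t$. It is also at most $Ct$, so it is nonpositive. That is,
\[
u_{i,t}\le b_{i,t}+c_it.
\]
Let $f^j_i$ be the derivative of $u^j_{i,t}$ at $t=0$. By convexity
$f^j_i\le u^j_{i,t}/t$. Letting $j\to\infty$ and then $t\to0$, we see that
$(f^j_i-\dot b_i-c_i)_+\to0$ in $L^1$. At the same time (E1) and
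\eqref{eq:ci} give
\[
\sum\int f^j_i\,\MA_i(0)\ge-1\ge\sum(S_i(v)+c_i)=\sum\int(\dot b_i+c_i)\,\MA_i(0).
\]
It follows that $f^j_i\to\dot b_i+c_i$ in $L^1$.

Let $q^j_t$, $t\in[0,1]$, be the geodesic from $0$ to $q^j$. Its initial
velocity $\dot q^j_i$ is $\ell_jf^j_i$ plus a constant. By
$\widetilde T$-invariance, $\rho_t\cdot q^j_t$ is the geodesic from $0$ to
$\rho_1\cdot q^j$. Its initial velocity is $\dot q^j_i-\tilde b_i$, where
$\tilde b_i$ is $\dot b_i$ minus its mean with respect to $\MA_{L_i}(0)$.
The distance formula in (E3) and the second inequality in \eqref{eq:q} now
give
\[
2\ell_j\sum\int f^j_i\,\tilde b_i\,\MA_{L_i}(0)\le1+\sum\int\tilde b_i^2\,\MA_{L_i}(0).
\]
The sum on the left converges to $\sum\int\tilde b_i^2\,\MA_{L_i}(0)>0$, while
$\ell_j\to\infty$. This contradiction completes the proof of
Proposition~\ref{prop:main}.

\subsection{Proof of Theorems~\ref{thm:fano} and \ref{thm:main}}
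Necessity is Proposition~\ref{prop:necessary}. Suppose that there is no
solution, and let $v=v_a$ be given by Proposition~\ref{prop:main}. It is
$\cG$-invariant, and it is special by Proposition~\ref{prop:special}.
Either $\beta(v)<0$, or $\beta(v)=0$ and $v$ is not a product. So the data
are not $G$-equivariantly K-stable for any $G$.

For rational $b$ near $a$, the valuation $v_b$ is divisorial, special and
$\cG$-invariant. If $\beta(v)<0$, then $\beta(v_b)<0$, since $v_b(\theta)$ is
continuous in $b$ by Lemma~\ref{lem:approx}. Suppose that $\delta=1$ and that
$\theta$ has algebraic singularities. Then $\beta(v_b)$ is linear and
nonnegative near $a$, and it vanishes at $a$, so it vanishes near $a$. By
Proposition~\ref{prop:special}, some rational $v_b$ is not a product. This
proves Theorem~\ref{thm:main}.

For Theorem~\ref{thm:fano} take $k=1$, $L_1=-K_M$, $\Delta=0$, $\theta=0$,
$T$ trivial, and $N_1$ a multiple of $-K_M$. Then $\cG=\mathrm{Aut}(M)$. A
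special degeneration whose central fiber is isomorphic to $M$ is a product,
so the theorem follows. \qed

\section{Some applications}\label{sec:examples}

\noindent{\bf Twisted K\"ahler-Ricci solitons.}
Let $M$ be a Fano manifold and $\alpha\in c_1(M)$ a K\"ahler form, invariant
under a compact group $G$ which contains and centralizes $T$. For
$t\in(0,1)$ take $L_1=-tK_M$ and $\theta=(1-t)\alpha$, and let $g_1$ be the
exponential of a linear function. After scaling, \eqref{eq:intro} is the
twisted soliton equation of \cite{DS}. For a special degeneration,
$\beta(v)=A(v)-tS_{-K_M,g}(v)$ with $g(x)=g_1(tx)$, which is the twisted
Futaki invariant as computed in \cite[Section 2]{DS}. The limit of $\alpha$
under a nontrivial degeneration is $\C^*$-invariant, so it is not a
K\"ahler form. K-stability in the sense of \cite{DS} therefore means that
$\beta>0$ on all nontrivial equivariant special degenerations.
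Theorem~\ref{thm:main} gives a twisted soliton at the same parameter $t$,
whereas \cite{DS} gives one at all smaller parameters.

\bigskip
\noindent{\bf Coupled K\"ahler-Einstein metrics.}
Let $(X,\Delta)$ be log Fano, with $-(K_X+\Delta)=\sum L_i$ for ample
$\Q$-line bundles $L_i$, and take $\theta=0$ and $T$ trivial. A divisorial
special $v$ gives test configurations of the $(X,L_i)$, whose
non-Archimedean potentials $\varphi_i$ satisfy $\varphi_i(v)=0$ and have
energy $S_i(v)$. Their coupled Ding invariant (see \cite{FH}) is
\[
\inf_w\Big(A(w)+\sum\varphi_i(w)\Big)-\sum S_i(v)\le\beta(v).
\]
So coupled Ding polystability, tested only on configurations equivariant
under any given group, implies that coupled K\"ahler-Einstein metrics
exist. This is the existence statement conjectured in \cite{HW}, with
Hashimoto's modification that the total spaces may depend on $i$. We make
no claim about the version with a common total space.

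\bigskip
\noindent{\bf A non-reductive group.}
We check Theorem~\ref{thm:fano} directly for the Fano threefold $X^a$ of
degree $22$ with $\mathrm{Aut}^0(X^a)=(\C,+)$, which is the example in
\cite{Zh}. The deformations of the Mukai-Umemura threefold form a
$PGL_2$-equivariant family over a neighborhood of the origin in the space
of binary octics \cite[Section 5]{Don}. The threefold $X^a$ corresponds to
the highest weight vector $x^8$, which is fixed by the unipotent group
$\{n(a)\}$. Let $\gamma(t)$ be the one-parameter subgroup with
$\gamma(t)n(a)\gamma(t)^{-1}=n(ta)$. Then $\gamma(t)x^8=t^4x^8\to0$, so $\gamma$
degenerates $X^a$ to the Mukai-Umemura threefold, and the Futaki invariant
is zero. On the fiber $\gamma(t)X^a$, the element $a\in\C$ acts by $n(ta)$.
This action commutes with $\C^*$, and it extends over $t=0$, where it is
trivial. So the degeneration is equivariant, and it is not a product.

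\bigskip
\noindent{\bf Proof of Theorem~\ref{thm:example}.}
Let $p=\frac23(1+\sqrt2)$ and $q=p/\sqrt2$. Then $p,q\in(1,2)$ and
$\frac1p+\frac1q=\frac32$. On $\C^2\subset\PP^2$, let $\psi$ be a regularized
maximum of
\[
p\log|x|^2,\qquad q\log|y|^2,\qquad 2\log(|x|^2+|y|^2).
\]
It defines a psh metric on $\cO(2)$ which is smooth away from the origin. Take
$k=1$, $L_1=\cO(1)$, $\Delta=0$ and $T$ trivial. If $v$ is centered at the
origin, then $v(\theta)=\min(pv(x),qv(y))$, and
\[
A(v)\ge v(x)+v(y)\ge\tfrac32v(\theta).
\]
Otherwise $v(\theta)=0$. So $\theta$ is klt. For nontrivial $v$, the equality
$v(\theta)=\frac23A(v)$ forces $pv(x)=qv(y)>0$, which is impossible if $v$ is
divisorial. Proposition~\ref{prop:necessary} for the Fubini-Study metric
gives $S(v)\le\frac13A(v)$. Hence $\beta(v)>0$ for nontrivial divisorial $v$.

The monomial valuation with weights $(\frac1p,\frac1q)$ has $A=\frac32$,
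$v(\theta)=1$ and $S=\frac12$, so $\beta(v)=0$. Suppose that it is a product.
The flow $\rho_t$ then moves almost every point to the origin, and
preserves the smooth measure $\theta^2$ on $\PP^2\setminus\{0\}$. This
measure has mass $4-pq>0$, which contradicts Poincar\'e recurrence. By
Proposition~\ref{prop:necessary} there is no solution. \qed

\section{Finite generation}\label{sec:fg}

In this section we prove Proposition~\ref{prop:special}. A
\emph{complement} of a pair $(X,\Delta')$ is an effective $\Q$-divisor
$\Gamma\sim_\Q-(K_X+\Delta')$ with $(X,\Delta'+\Gamma)$ log canonical. A valuation
is an \emph{lc place} of $\Gamma$ if its log discrepancy for this pair is
zero. We rely on the following result \cite[Theorem 4.2]{LXZ}.

\begin{thm}[Liu-Xu-Zhuang]\label{thm:LXZ}
Let $(X,\Delta')$ be log Fano, and let $v$ be monomial on a log smooth model
$(Y',E)$ of this pair. Suppose that $v$ is an lc place of a complement
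whose strict transform on $Y'$ is greater than or equal to an effective
ample $\Q$-divisor containing no stratum of $E$. Then the associated graded
ring of $v$ on the anticanonical ring is finitely generated, and the
induced degeneration of $(X,\Delta')$ is klt.
\end{thm}

The next lemma is a variant of arguments in \cite{BLX} and
\cite[Section 3]{LXZ}.

\begin{lem}\label{lem:complement}
Let $(X,\Delta')$ be klt. Suppose that for every $\eta>0$ there is a
$\Q$-divisor $\Gamma\ge0$ with $(X,\Delta'+\Gamma)$ log Fano and
$A_{X,\Delta'+\Gamma}(v)<\eta$. Then $v$ is an lc place of a complement of
$(X,\Delta')$.
\end{lem}
\begin{proof}
By Birkar~\cite[Theorem 1.7 and 6.1]{Bir} there is an integer $N$, depending
only on $n$ and the coefficients of $\Delta'$, with the following property.
Let $Z$ be $\Q$-factorial of Fano type and of dimension $n$. Suppose that
each coefficient of $B$ is a coefficient of $\Delta'$ or has the form
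$1-\frac1m$, and that $(Z,B)$ has a complement. Then there is $B^+\ge B$ with
$(Z,B^+)$ log canonical and $N(K_Z+B^+)\sim0$.

Write $v=v_a$ with $\Q$-independent weights, on a log resolution of
$(X,\Delta')$. The function $f(b)=A_{X,\Delta'+\Gamma}(v_b)$ is convex and
homogeneous, and $0\le f(b)\le A_{X,\Delta'}(v_b)$. So it is Lipschitz on a
conical neighborhood of $a$, with a constant $C$ independent of $\Gamma$. The
ray through $a$ is dense in $\R^r/\mathbf Z^r$. We can therefore find
integer vectors $b_j=q_ja+e_j$ in this neighborhood, with
$C|e_j|<\frac1{2(N+1)}$ and with $0$ in the convex hull of the $e_j$. For
small $\eta$ we get $f(b_j)<\frac1{N+1}$. Each $v_{b_j}$ is an integer multiple
of some $\mathrm{ord}_{E_j}$, so $A_{X,\Delta'+\Gamma}(E_j)<\frac1{N+1}$.

By \cite[Corollary 1.4.3]{BCHM} there is a $\Q$-factorial model $Z\to X$
extracting exactly those $E_j$ which are exceptional, and $Z$ is of Fano
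type. Let $B$ have coefficient $1-\frac1{N+1}$ along the $E_j$, and agree with
$\Delta'$ elsewhere. It lies below the crepant pullback of $\Delta'+\Gamma$, so
$(Z,B)$ has a complement. Since $NB^+$ is integral, $B^+$ has coefficient
$1$ along each $E_j$. Pushing it forward gives a complement of $(X,\Delta')$
for which all the $v_{b_j}$ are lc places. As $a$ is a nonnegative
combination of the $b_j$, convexity shows that $v$ is an lc place too.
\end{proof}

From now on $v$ is as in Proposition~\ref{prop:special}.

\begin{lem}\label{lem:many}
For every effective Cartier divisor $F$ there is $\eps>0$ such that $v$ is
an lc place of a complement $\Gamma\ge\eps F$ of $(X,\Delta)$.
\end{lem}
\begin{proof}
Fix $\eta\in(0,\frac12)$ and put $\delta'=(1-\eta)\delta$. We choose rational
classes $L_i'\ge L_i$ close to $L_i$, and then a large divisible $m$. We write
$\Psi$ for errors which can be made arbitrarily small in this way. Let
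$\Lambda_m$ and $\fb_m$ be given by Lemma~\ref{lem:approx} for $\psi$. By
Proposition~\ref{prop:S}, every nontrivial $T$-invariant $w$ satisfies
\begin{equation}\label{eq:klt}
\frac{w(\fb_m)}m+\delta'\sum S^m_{L_i',g_i}(w)\le A(w)-\eta A_\theta(w)+\Psi A(w)<A(w).
\end{equation}

An eigenbasis of $H^0(mL_i')$ compatible with $v$ defines the $T$-invariant
divisor
\[
\Theta_{i,g}=\frac{\sum_jg(\alpha_j/m)\,\mathrm{div}(s_j)}{m\sum_jg(\alpha_j/m)}\sim_\R L_i'.
\]
We have $w(\Theta_{i,g})\le S^m_{L_i',g}(w)$ for $T$-invariant $w$, with equality
for $w=v$. Since $F$ need not be invariant, we split off an unweighted
part. Near the moment polytope write $g_1=g_0+g'$, with $g_0>0$ constant and
$g'>0$. Then $S^m_{L_1',g_1}=cS^m_{L_1'}+(1-c)S^m_{L_1',g'}$, where $c\in(0,1)$
has a positive lower bound independent of our choices. Put
$\Theta=(1-c)\Theta_{1,g'}+\sum_{i\ge2}\Theta_{i,g_i}$.

We claim that
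\begin{equation}\label{eq:klt2}
\frac{w(\fb_m)}m+\delta'w(\Theta)+\delta'c\,S^m_{L_1'}(w)<A(w)
\end{equation}
for all divisorial $w$, invariant or not. We use Borel's fixed point
theorem as in Golota~\cite{Gol}. Let $h=h^0(mL_1')$. Then $S^m_{L_1'}(w)$ is the
maximum of $\frac1{mh}\sum_jw(\fb(V_j))$ over complete flags $V_\bullet$ in
$H^0(mL_1')$, where $\fb(V_j)$ is the base ideal. Consider the flags for which
\[
\Big(X,\ \Delta+\delta'\Theta,\ \fb_m^{1/m}\prod_j\fb(V_j)^{\delta'c/mh}\Big)
\]
is not klt. They form a Zariski closed $T_\C$-invariant set. If it were
nonempty it would contain a fixed flag, and a divisor on an equivariant
log resolution would then violate \eqref{eq:klt}. This proves the claim.

Choose a basis of $H^0(mL_1')$ compatible both with $v$ and with the
filtration by multiples of $F$ \cite[Lemma 3.1]{AZ}. Let
$B=\frac1{mh}\sum\mathrm{div}(s_j)$ for this basis. For a small fixed rational
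$e>0$, the volume of $L_1'-eF$ is at least half that of $L_1'$, so
$B\ge\frac e3F$. For general $M\in\Lambda_m$ put
\[
\Gamma=\tfrac1mM+\delta'(\Theta+cB).
\]
By \eqref{eq:klt2} the pair $(X,\Delta+\Gamma)$ is klt. The class
$-(K_X+\Delta+\Gamma)$ is within $\Psi$ of $(1-\delta')\sum L_i$, so it is ample.
We have $\Gamma\ge2\eps F$ for a rational $\eps>0$ independent of $\eta$, and
\[
A(v)-v(\Gamma)\le A_\theta(v)-\delta'S(v)+\Psi A(v)=\eta A_\theta(v)+\Psi A(v).
\]
Perturb the coefficients of the Cartier divisors in $\Gamma$ to be rational,
and apply Lemma~\ref{lem:complement} to $(X,\Delta+\eps F)$.
\end{proof}

\begin{lem}\label{lem:polarize}
For every ample line bundle $N$ there is a log Fano pair $(X,\Delta+B)$ with
$B\ge0$ and $-(K_X+\Delta+B)\sim_\Q cN$, $0<c<1$, for which the conclusion of
Lemma~\ref{lem:many} also holds.
\end{lem}
\begin{proof}
Add a general ample $\Q$-divisor to the boundary found after
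Lemma~\ref{lem:approx}. We get a $\Q$-Cartier $B_0\ge0$ with $(X,\Delta+B_0)$
klt and $-(K_X+\Delta+B_0)\sim_\Q c_0N$, where $0<c_0<1$. Choose
$F_0\in|qN|$ with $F_0\ge B_0$, and a complement $\Gamma_0\ge\eps_0F_0$ from
Lemma~\ref{lem:many}, with $\eps_0<1/q$ rational. For rational
$0<e\le(1-e)\eps_0$ put
\[
B=(1-e)(\Gamma_0-\eps_0F_0)+eB_0.
\]
Then $(X,\Delta+B)$ is klt, $c=(1-e)\eps_0q+ec_0$, and $B\le(1-e)\Gamma_0$. If
$\Gamma\ge\eps F$ is given by Lemma~\ref{lem:many}, then
$(1-e)\Gamma_0+e\Gamma-B\ge e\eps F$ is a complement of $(X,\Delta+B)$ with $v$ as
an lc place.
\end{proof}

\subsection*{Proof of Proposition~\ref{prop:special}}
Given $N$ and $B$ as in Lemma~\ref{lem:polarize}, let $(Y',E)$ be a log
smooth model of $(X,\Delta+B)$ on which $v$ is monomial. Let $H'$ be a general
very ample divisor on $Y'$, with image $H$ in $X$. Choosing $F\ge H$, we get a
complement $\Gamma\ge\eps H$ to which Theorem~\ref{thm:LXZ} applies. For $N=N_j$
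this gives the klt degenerations in Definition~\ref{defn:stable}. Finite
generation passes from a Veronese subring to the whole ring, since the
associated graded ring is a domain.

To treat $R$ when $l>1$, take $N=\sum N_j$, and let
$p:Z=\PP(\bigoplus N_j)\to X$, so that $R$ is the section ring of $\cO_Z(1)$.
The coordinate divisors $H_j\sim\cO_Z(1)-p^*N_j$ satisfy
$K_Z+\sum H_j\sim p^*K_X$. Hence
\[
\Delta_Z=p^*(\Delta+B)+(1-c)\sum H_j
\]
is a klt boundary with $-(K_Z+\Delta_Z)\sim_\Q cl\,\cO_Z(1)$. Choose
$F_1\in|N_1|$ with $v(F_1)=0$, and a complement $\Gamma\ge\eps(H+F_1)$ of
$(X,\Delta+B)$ with lc place $v$, where $\eps<c$. For general
$H_Z\in|\cO_Z(1)|$, the divisor
\[
p^*(\Gamma-\eps F_1)+c\sum H_j-\eps H_1+\eps H_Z
\]
is a complement of $(Z,\Delta_Z)$. The trivial extension of $v$ to $Z$ is an lc
place of it, and is monomial on $Y'\times_XZ$. There the strict transform
of the complement contains $\eps$ times the sum of the pullbacks of $H'$ and
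$H_Z$, which is ample and contains no stratum of the preimage of $E$. By
Theorem~\ref{thm:LXZ}, $\gr_vR$ is finitely generated. So $v$ is special.

The log discrepancies of $v_b$, for the finitely many complements and
pairs $(Y',E)$ just used, are nonnegative and linear near $a$, and vanish
at $a$. So they vanish near $a$. Thus $v_b$ is a monomial lc place of the
same complements, and it is special.

Choose $T$-eigensections $s_1,\dots,s_p$ whose initial terms generate
$\gr_vR$, and let $V_1,\dots,V_p$ be the multigraded pieces of $R$ containing
them. As the weights $a$ are $\Q$-independent, initial terms have the form
$cz^\kappa$, with $c$ a function on the center. For $b$ near $a$, the elements
of a compatible basis of $V_j$ keep the same initial terms for $v_b$, and the
order of their exponents is unchanged. So $v_b$ and $v$ define the same flag
in each $V_j$. Choose monomials in the $s_j$ which give a basis of
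$\gr_vR$. Their initial terms for $v_b$ are the same as for $v$, so they
form a basis of $R$ compatible with $v_b$, on which $v_b$ is linear in $b$.

If $h\in\cG$ fixes $v$, then it preserves the flags, so
$v_b(h^*s_j)=v_b(s_j)$. Using the monomial basis we get $v_b(h^*s)\ge v_b(s)$
for all $s$. The same holds for $h^{-1}$, so $h$ fixes $v_b$. The monomial
basis and Proposition~\ref{prop:S}(b) show that $S_{L,g}(v_b)$ is linear
for rational $L$, on a neighborhood of $a$ independent of $L$. By
Proposition~\ref{prop:S}(a) this holds for all $L$.

Finally, write $a=\sum t_jb_j$ as a convex combination of nearby rational
vectors, and suppose that the $v_{b_j}=\wt_{\xi_j}$ are products. The flow of
$\xi=\sum t_j\xi_j$ preserves $\Delta$ and $\theta$. Since the flags agree and
the values are linear in $b$, this vector field satisfies
\eqref{eq:product} for those generators which lie in $R(N_1)$. By the
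Leibniz rule it does so for monomials in them, and hence for all
sections. So $v$ is a product. \qed

\section{Necessity of stability}\label{sec:necessity}

We need the equality case of Berndtsson's convexity theorem~\cite{Ber}.
Versions for singular varieties appear in \cite{BBEGZ, CDS, DS, HL}; see
also the recent work \cite{LSWZ}. We give a proof covering our setting,
based like Berndtsson's on $L^2$ estimates.

\begin{prop}\label{prop:rigid}
Let $u_{i,t}$, $t>0$, be psh paths of bounded $T$-invariant potentials, locally
uniformly bounded in $t$, and put $\eta_{i,t}=\omega_i+dd^cu_{i,t}$. Suppose
that $\cL(u_t)$ is affine. Then there is a holomorphic vector field $V$
commuting with $T$, whose complex flow $F_\zeta$ preserves $\Delta$ and
$\theta$, such that $F_\zeta^*\eta_{i,t+\mathrm{Re}\,\zeta}=\eta_{i,t}$.
\end{prop}
\begin{proof}
Adding an affine function of $t$, we can assume that
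$\int e^{-U_t}d\mu=1$. Let $\mathbf D=\{|\zeta-\zeta_0|<r\}$ be relatively compact
in the right half plane. Let $X^\circ\subset X_{reg}\setminus\Delta$ be an affine
open set with an \'etale map to $\C^n$, on which all our line bundles are
trivial. We use the resulting flat coordinates on the Stein manifold
$\mathcal M=X^\circ\times\mathbf D$. Write $e^{-\Phi}$ for the density of
$e^{-U_{\mathrm{Re}\,\zeta}}\mu$, so that $\Phi$ is psh. A multiple of $\mu$ has
density $e^{-\Phi_0}$, with $\Phi\le\Phi_0\le\Phi+C$ and $dd^c\Phi_0\ge\omega_1$.

Let $\gamma=-3\log(r^2-|\zeta-\zeta_0|^2)$ and $f=\gamma_\zeta$. The density of
$\mu$ is locally bounded below on $X_{reg}$. So a holomorphic function in
$L^2(\mathcal M,e^{-\Phi-\gamma})$ extends to $X_{reg}\times\mathbf D$, and by
normality it depends only on $\zeta$. By rotational symmetry $f$ is
orthogonal to all such functions, and integration by parts gives
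\[
\|f\|^2=\int_{\mathbf D}|\gamma_\zeta|^2e^{-\gamma}=\int_{\mathbf D}\gamma_{\zeta\bar\zeta}e^{-\gamma}=:K.
\]

For the weight $(1-\eps)\Phi+\eps\Phi_0+\gamma$, the squared distance from $f$
to the holomorphic functions is therefore at least $e^{-C\eps}K$. Exhaust
$\mathcal M$ by smoothly bounded strictly pseudoconvex domains, and
regularize the weight from above. By Montel's theorem and Fatou's lemma
the corresponding distances converge. We obtain domains $\mathcal M_\eps$
exhausting $\mathcal M$ as $\eps\to0$, and smooth psh functions
$\Phi_\eps\ge\Phi$ near $\overline{\mathcal M_\eps}$, with the following
properties. They are locally uniformly bounded above, converge to $\Phi$
almost everywhere, and satisfy $dd^c\Phi_\eps\ge\eps\omega_1$. Moreover the
component $f_\eps$ of $f$ orthogonal to the holomorphic functions in
$L^2(\mathcal M_\eps,e^{-\Phi_\eps-\gamma})$ satisfies
$\|f_\eps\|^2\ge K-C\eps$. Below, norms and integrals refer to this space. In
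it $\|f\|^2\le K$, so $\|f-f_\eps\|^2\le C\eps$.

Write $f_\eps=\dbar^*\alpha$ with $\dbar\alpha=0$, and view the coefficients
$\alpha_a$ as a vector field, with component $\alpha_\zeta$ along $\mathbf D$.
The Morrey-Kohn-H\"ormander inequality \cite[Section 2.1]{Hor} gives
\[
\sum_{a,b}\|\partial_{\bar b}\alpha_a\|^2+c\eps\int|\alpha|^2_{\omega_1}
+\int\gamma_{\zeta\bar\zeta}|\alpha_\zeta|^2\le\|f_\eps\|^2.
\]
We also have
$\|f_\eps\|^2=\langle\dbar f,\alpha\rangle=\int\gamma_{\zeta\bar\zeta}\overline{\alpha_\zeta}$
and $\int\gamma_{\zeta\bar\zeta}\le K$. Completing the square,
\[
\sum_{a,b}\|\partial_{\bar b}\alpha_a\|^2+c\eps\int|\alpha|^2_{\omega_1}
+\int\gamma_{\zeta\bar\zeta}|\alpha_\zeta-1|^2\le K-\|f_\eps\|^2\le C\eps.
\]
Along a subsequence, $\alpha$ therefore converges weakly in $L^2_{loc}$ to a
holomorphic vector field $W=\partial_\zeta+V_\zeta$. Also
$\alpha e^{-\Phi_\eps/2}$ converges weakly to $We^{-\Phi/2}$, and
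$e^{-\Phi_\eps/2}\to e^{-\Phi/2}$ in $L^2_{loc}$. So the equation
$\dbar^*\alpha=f_\eps$ passes to the limit, and after cancelling
$\gamma_\zeta$ it reads
\[
\sum_a\partial_a(W_ae^{-\Phi})=0.
\]
Since $|V_\zeta|_{\omega_1}$ is square integrable for $e^{-\Phi-\gamma}$, the field
$W$ extends to $X_{reg}\times\mathbf D$, and by normality to $X\times\mathbf D$.

Use the flow of $W$ to change the trivialization of $X\times\mathbf D$ so that
$W=\partial_\zeta$. The last equation and its conjugate say that the
fiberwise measure is then independent of $\zeta$. This holds first off an
analytic subset, which meets almost every $\{x\}\times\mathbf D$ in a
discrete set, and so it holds everywhere. The curvature of this measure is
$\sum\Omega_i+\theta+[\Delta]$, where $\Omega_i=\omega_i+dd^c_{x,\zeta}u_i$ and all
currents are taken on $X\times\mathbf D$. Its
$d\zeta\wedge d\bar\zeta$ coefficient in the new trivialization vanishes. All
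the summands are positive, so each has zero contraction with $W$. Being
closed, each is preserved by the flow of $W$.

The field $W$ is the only holomorphic lift of $\partial_\zeta$ with
$\iota_W\Omega_1=0$. Indeed, the difference of two lifts is a vertical field
in the kernel of $\Omega_1$. Near a point where it is nonzero, $\Omega_1$ is
pulled back from its local orbit space, so $\eta_{1,t}^n=0$ there. This is
impossible, since $\eta_{1,t}^n$ does not charge proper analytic sets. By
uniqueness the fields $W$ for different discs glue, and they are invariant
under $T$ and under imaginary translations of $\zeta$. As $V_\zeta$ is
holomorphic in $\zeta$, it is constant.
\end{proof}

\subsection*{Proof of Proposition~\ref{prop:necessary}}
Let $\varphi$ be a solution with $\varphi_i\le0$, and let $v$ be $T$-invariant.
For each $j$ choose normalized $v$-admissible rays $w^j_i$ and a time
$\ell_j\ge j$ with $E_i(w^j_{i,\ell_j})\ge\ell_j(S_i(v)-1/j)$ for all $i$. Let
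$u^j_{i,t}$, $t\in[0,\ell_j]$, be the geodesic from $\varphi_i$ to
$w^j_{i,\ell_j}$. Then $\varphi_i\le u^j_{i,t}\le\varphi_i+Ct$, with $C$
independent of $j$. The supremum over $\Pi_t$ of the local potential of
$u^j_{i,t}$ is convex in $t$. It is bounded above at both ends,
independently of $j$, by the remark after \eqref{eq:adm}. So a
subsequential limit is a tuple of $v$-admissible rays with
\[
\varphi_i\le u_{i,t}\le\varphi_i+Ct,\qquad E_i(u_{i,t})\ge E_i(\varphi_i)+tS_i(v).
\]
Since $\varphi$ minimizes $D$, and $\cL(u_t)$ is convex and satisfies
\eqref{eq:Lbound}, we get
\[
\cL(\varphi)+tS(v)\le\cL(u_t)\le\cL(\varphi)+tA_\theta(v).
\]
Thus $\beta(v)\ge0$.

If $\beta(v)=0$, then $\cL(u_t)$ is affine and Proposition~\ref{prop:rigid}
applies. Let $\xi=-2V$. Its imaginary flow preserves $\eta_{1,1}^n$. In the
embedding by $N_1$ this measure gives no mass to hyperplanes, so its
stabilizer in the projective linear group is compact. Hence $\xi$ is split.
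Let $v'=\wt_\xi$. We have $u_{1,t}=b_t+c(t)$, where
$b_t=\rho^\#_{1-t}u_{1,1}$ is a ray as in Lemma~\ref{lem:flow}. Both $u_{1,t}$
and $b_t$ are bounded below. The first is bounded above on the polydiscs
of $v$, and the second on those of $v'$. So $c(t)$ is bounded. It follows
that $u_1$ is admissible for both $v$ and $v'$, and that the slope of its
energy is $S_1(v)=S_1(v')$. By Proposition~\ref{prop:S}(c) we get $v=v'$, so
$v$ is a product. \qed

\end{document}
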